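\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbf{a}}
\newcommand{\Ah}{\mathbf{a}_{\mathsf h}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
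\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title[The maximum of the corrector]{The maximum of the corrector in planar stochastic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider divergence-form elliptic equations in the plane whose random coefficients have a finite range of dependence. We prove that the maximum of the normalized corrector over a square of side $N$, centered at $2\log N-\frac34\log\log N$, converges in law. The limit is a Gumbel variable, randomly shifted by the logarithm of the critical multiplicative chaos of a generalized Gaussian free field. The ellipticity ratio is arbitrary, and no product structure is assumed. We deduce the exact first-order asymptotics of the homogenization error in the uniform norm.

\bigskip
\noindent\textsc{MSC 2020:} 35B27, 35R60, 60G70, 60G60.

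\medskip
\noindent\textsc{Keywords:} quantitative homogenization, log-correlated fields, extremes, multiplicative chaos.
\end{abstract}

\maketitle

\section{Heuristics}\label{s:heu}

This section explains what should be true, and why it does not follow from the known scaling limit. Nothing in it is used in the proofs.

\subsection{The corrector as a branching process}

Let $\phi$ be a corrector of a random operator $-\nabla\cdot\A\nabla$ with homogenized matrix $\Ah$. Gu and Mourrat \cite{GM}, in a derivation obtained with Armstrong, explained why the large-scale averages of $\phi$ behave like those of the generalized Gaussian free field
\begin{equation}\label{e:gff}
-\nabla\cdot\Ah\nabla\Phi=\nabla\cdot(\Q^{1/2}W),
\end{equation}
where $W$ is a vector white noise. They also noticed that extrapolating their Gaussian description down to the unit scale, without justification, predicts the correct $L^2$ size of the homogenization error.

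In the plane this extrapolation predicts much more. Each unit of logarithmic scale contributes the same variance $\g$ to $\Phi$, and two points share the scales larger than their distance. Thus $\Phi/\sqrt\g$ resembles a branching Brownian motion. Its maximum over a square of side $N$ should then be $2\log N-\frac34\log\log N$, up to a random term of order one.

\subsection{Separating the scales}

The maximum is not a continuous function on the space of distributions. It is attained at a point where every scale is atypical, including the microscopic ones. These scales are not Gaussian. They are also not independent of the larger scales, since one environment produces all of them.

We remove this dependence as follows. Averages over a box of side $R$ fluctuate by $R^{-1}$. One should therefore be able to resample them by altering only about $R$ of the $R^2$ unit cells of the box. The scale $R$ can then be replaced by an independent Gaussian field, while the environment stays unchanged near most points. If the altered cells miss the maximum with a probability that is summable over the scales, we can replace all large scales, one after the other. The microstructure then survives only as an independent decoration, which shifts the maximum by a constant.

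\section{Introduction}

\subsection{Main result}

Let $\A$ be a random field of symmetric matrices on $\R^2$ with $I\le\A\le\Lambda I$, whose law is invariant under translations by $\Z^2$. We write $\F(U)$ for the $\sigma$-algebra generated by the restriction of $\A$ to $U$. We assume a finite range of dependence. After a dilation by an integer factor, this means that $\F(U)$ and $\F(V)$ are independent whenever $\operatorname{dist}(U,V)\ge1$.

For $p\in\R^2$, the corrector $\phi=\phi^{(p)}$ is the solution of
\[
\nabla\cdot\A(p+\nabla\phi)=0\qquad\text{in }\R^2
\]
whose gradient is stationary, locally square integrable in the mean, and has mean zero over the unit cell. It is continuous and defined up to an additive constant. The \emph{homogenization commutator} is
\[
\Xi:=(\A-\Ah)(p+\nabla\phi).
\]
There is a nonnegative matrix $\Q=\Q(p)$ such that, for $g\in C_c^\infty(\R^2;\R^2)$,
\begin{equation}\label{e:Q}
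\lim_{r\to\infty}\var\Big[r^{-1}\int g(x/r)\cdot\Xi(x)\,dx\Big]=\int g\cdot\Q g .
\end{equation}
This is the matrix in \eqref{e:gff}; see \cite{AKM,GO}, or Lemma~\ref{l:coup} below. We set
\[
\g=\g(p):=\frac{\tr(\Ah^{-1}\Q)}{4\pi\sqrt{\det\Ah}},\qquad \square_N:=[0,N]^2,\qquad m_n:=2n-\tfrac34\log n .
\]
When $\Q\ne0$, let $Z$ be the critical multiplicative chaos on $\square_1$ of the field $\g^{-1/2}(\Phi-\fint_{\square_1}\Phi)$. This random measure is constructed in Section~\ref{ss:gauss} from $\Ah$ and $\Q$ alone.

\begin{thm}\label{t:main}
Assume that $\Q\neq0$. Then $0<Z(\square_1)<\infty$ almost surely, and there exists $\beta\in(0,\infty)$ such that for every $f\in C(\square_1)$,
\begin{multline*}
\lim_{N\to\infty}\P\Big[\max_{x\in\square_N}\Big(\frac{\phi(x)-\fint_{\square_N}\phi}{\sqrt\g}+f\Big(\frac xN\Big)\Big)\le2\log N-\frac34\log\log N\Big]\\
=\E\exp\Big(-\beta\int e^{2f}\,dZ\Big).
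\end{multline*}
In particular, if $G$ is a standard Gumbel variable independent of $Z$, then
\[
\frac1{\sqrt\g}\Big(\max_{\square_N}\phi-\fint_{\square_N}\phi\Big)-2\log N+\frac34\log\log N\ \Longrightarrow\ \frac12\big(G+\log(\beta Z(\square_1))\big).
\]
\end{thm}

\begin{rem}
Beyond $\Ah$ and $\Q$, the law of the coefficients enters only through the constant $\beta$. Some nondegeneracy is necessary, since periodic media satisfy our other assumptions. Lemma~\ref{l:nondeg} shows that $\Q\neq0$ for every nonconstant scalar i.i.d.\ checkerboard and every $p\ne0$.
\end{rem}

The theorem determines the size of the homogenization error in the uniform norm.

\begin{cor}\label{c:sol}
Let $F\in C_c^\infty(\R^2;\R^2)$. Let $u_\eps$ and $u_{\mathsf h}$ be the finite-energy solutions, vanishing at infinity, of
\[
-\nabla\cdot\A(\cdot/\eps)\nabla u_\eps=\nabla\cdot F=-\nabla\cdot\Ah\nabla u_{\mathsf h}\qquad\text{in }\R^2.
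\]
Then, in probability,
\[
\lim_{\eps\to0}\frac{\|u_\eps-u_{\mathsf h}\|_{L^\infty(\R^2)}}{\eps\,|\log\eps|}=2\max_{\R^2}\sqrt{\g(\nabla u_{\mathsf h})}.
\]
\end{cor}

We reduce Theorem~\ref{t:main} to two propositions. Multiplying $p$ by a constant, we may assume that $\g=1$. We write $n=\log N$ and
\[
\M_N(\psi):=\max_{\square_N}\big(\psi+f(\cdot/N)\big)-\fint_{\square_N}\psi-m_n .
\]
In Section~\ref{s:setup} we define the part $\phi_\ell$ of the corrector that lives on scales below $e^\ell$, and the part $\Phi_{\ell,\infty}$ of the Gaussian field that lives on scales above $e^\ell$. In the next two statements these fields are \emph{independent}, and $\ell\ge1$ is an integer.

\begin{prop}\label{p:replace}
The L\'evy--Prokhorov distance between the laws of $\M_N(\phi)$ and $\M_N(\phi_\ell+\Phi_{\ell,\infty})$ tends to $0$ as $N\to\infty$ and then $\ell\to\infty$.
\end{prop}

\begin{prop}\label{p:decor}
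Almost surely $0<Z(\square_1)<\infty$. For every $\ell$ there exists $\beta_\ell\in(0,\infty)$ such that for every $f\in C(\square_1)$,
\[
\lim_{N\to\infty}\P\big[\M_N(\phi_\ell+\Phi_{\ell,\infty})\le0\big]=\E\exp\Big(-\beta_\ell\int e^{2f}\,dZ\Big).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Adding constants to $f$ in Proposition~\ref{p:decor} shows that $\M_N(\phi_\ell+\Phi_{\ell,\infty})$ converges in law to $\frac12(G+\log(\beta_\ell\int e^{2f}dZ))$. By Proposition~\ref{p:replace}, these limit laws form a Cauchy sequence in $\ell$. They are translates of one another, so $\beta_\ell$ converges in $(0,\infty)$. The limit law has no atoms, and the theorem follows.
\end{proof}

\subsection{Context}

The Gaussian scaling limit of the corrector was established on the lattice in \cite{MO,MN}, and that of solutions in \cite{GM}, for $d\ge3$. The continuum theory under a finite range of dependence, which includes $d=2$, is due to Armstrong, Kuusi and Mourrat \cite{AKM1,AKM} and to Gloria and Otto \cite{GO}. The commutator and its approximate locality were put at the center of the subject in \cite{DGO}. These works describe $\phi$ as a distribution, and bound its typical size in the plane by $\sqrt{\log N}$. Through a union bound they give the estimate $(\log N)^{1+o(1)}$ for the maximum. To our knowledge, even the leading constant in Theorem~\ref{t:main} is new.

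The form of the limit goes back to Bramson \cite{Br} for branching Brownian motion; see \cite{Ai} for branching random walks. It was proved for the discrete Gaussian free field in \cite{BDZ}, and for general log-correlated Gaussian fields in \cite{Ma,DRZ}. The article \cite{SZ} treats fields that are Gaussian conditionally on a random environment. Among non-Gaussian fields, the sine-Gordon field has been handled by a coupling with the free field \cite{BH}. For Ginzburg--Landau fields, the leading order is obtained in \cite{BW} and tightness in \cite{SWZ}.

The main new ingredient here is Lemma~\ref{l:step}, which makes one scale of the corrector Gaussian and independent of the finer scales. The proof of Proposition~\ref{p:decor} adapts the truncated moment method of \cite{Ai,BDZ,Ma} to a non-Gaussian decoration. The construction of $Z$ follows \cite{DRSV,La}, and the decomposition of the Green function follows \cite{HS}. Besides classical facts, we rely on four results, each stated where it is used: the corrector estimates of \cite{AKM}, a Gaussian approximation theorem \cite{Za}, the tightness of Gaussian maxima \cite{Ac}, and the Chen--Stein bound \cite{AGG}.

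\subsection{Organization of the paper}

Section~\ref{s:setup} sets up the decompositions over scales. Section~\ref{s:coup} couples the corrector with Gaussian fields. Propositions~\ref{p:replace} and \ref{p:decor} are proved in Sections~\ref{s:replace} and \ref{s:max}, and Corollary~\ref{c:sol} in Section~\ref{s:sol}. The appendix contains three technical lemmas.

\section{Setup}\label{s:setup}

\subsection{Notation}

\begin{itemize}
\item The constants $c,C>0$ may depend on $\Lambda$, $p$ and $f$, and may change from line to line.
\item For $x\in\Z^2$, the \emph{cell} $Q_x$ is $x+[0,1]^2$. We set $\LL_N=\Z^2\cap[0,N)^2$.
\item For a vector field $F$ we write $F(g)=\int g\cdot F$. The class $\T_r$ consists of the $C^2$ vector fields $g$ that are supported in a ball of radius $r$ and satisfy $|\nabla^ig|\le r^{-1-i}$ for $i=0,1,2$.
\item We write $X=\cO(\theta)$ if $\|X\|_{L^q(\P)}\le Cq^C\theta$ for all $q\ge2$. This implies $\P[|X|>t\theta]\le C\exp(-t^c)$.
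\item We write $X=\cO_*(\theta)$ if $\|X\|_{L^q(\P)}\le Cq^{2/3}\theta$ for all $q\ge2$. This implies $\E e^{\lambda|X|}\le C\exp(C(\lambda\theta)^3)$.
\item We set $\omega(v)=(1+v_+)^2e^{2v}$ and $\omega(-\infty)=0$. Note that $\omega(u+v)\le\omega(u)\omega(v)$.
\end{itemize}

We use two facts without further mention. First, consider $m$ centered variables of size $\cO(\theta)$ that can be split into a bounded number of families of independent variables. By the Marcinkiewicz--Zygmund inequality, their sum is $\cO(\sqrt m\,\theta)$. Second, pointwise moment bounds on convolutions with smooth kernels extend to suprema over balls, by applying them to derivatives and using the Sobolev inequality.

\subsection{Properties of correctors}

Define the flux corrector $\sigma=\sigma^{(p)}$ by $\nabla^\perp\sigma=\A(p+\nabla\phi)-\Ah p$. By planar duality, $\sigma$ is a corrector for the coefficient field $\Lambda\A/\det\A$, which satisfies our assumptions. Hence all estimates on correctors apply to $\sigma$. Let $P_t=e^{t\Delta}$.

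\begin{prop}[{\cite[Theorem 4.1]{AKM}}]\label{p:AKM}
For $x\in\R^2$ and $t\ge1$,
\[
P_t\nabla\phi(x)=\cO_*(t^{-1/2}),\qquad\|\nabla\phi\|_{L^2(B_1(x))}=\cO_*(1).
\]
\end{prop}

The second bound follows from the $L^2$ estimate on $\phi$ in the cited theorem and Caccioppoli's inequality. By Meyers' estimate, it also holds in $L^q(B_1(x))$ for some $q>2$.

Let $g\in\T_r$ and $r\ge1$. We write $g=P_{r^2}g-\int_0^{r^2}P_t\Delta g\,dt$, and use $\|g\|_{L^1}\le Cr$ and $\|\Delta g\|_{L^1}\le C/r$. Since $\Xi=\nabla^\perp\sigma-\Ah\nabla\phi$, we obtain
\begin{equation}\label{e:clt}
\nabla\phi(g)=\cO_*(1),\qquad\Xi(g)=\cO_*(1).
\end{equation}

Fix a nonzero $\kappa\in C_c^\infty(B_{1/2})$ such that $\hat\kappa$ is a nonnegative function of $\xi\cdot\Ah\xi$ and $\hat\kappa(0)>0$. For $j\in\R$, set
\[
\Gamma_j(x)=\int_{-\infty}^j\kappa(e^{-v}x)\,dv,\qquad
\vartheta_j(\xi)=(\xi\cdot\Ah\xi)\,\hat\Gamma_j(\xi)=\vartheta_0(e^j\xi).
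\]
The function $\vartheta_0$ is nondecreasing along rays, and we normalize $\kappa$ so that it tends to $1$ at infinity. Then $1-\vartheta_j=\hat\rho_j$, where $\rho_j=e^{-2j}\rho_0(e^{-j}\cdot)$ and $\rho_0\in C_c^\infty(B_{1/2})$ has integral $1$. The corrector equation reads $-\nabla\cdot\Ah\nabla\phi=\nabla\cdot\Xi$. Therefore
\begin{equation}\label{e:phij}
\phi_j:=\phi-\rho_j*\phi=\nabla\Gamma_j*\Xi ,
\end{equation}
where convolutions of vector fields include a scalar product. The field $\phi_j$ is stationary, with mean zero over a cell.

We have $\nabla\Gamma_j=\nabla\Gamma_0+\int_0^je^{-v}(\nabla\kappa)(e^{-v}\cdot)\,dv$. The integrand belongs to $C\T_{e^v}$, and $\nabla\Gamma_0\in L^{q}$ for all $q<2$. By \eqref{e:clt} and Meyers' estimate, for $j\ge0$,
\begin{equation}\label{e:crude}
\max_{Q_x}|\phi_j|=\cO_*(1+j),\qquad\sup_{B_{e^j}(x)}|\rho_j*\nabla\phi|=\cO_*(e^{-j}).
\end{equation}
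In particular, in a ball of radius $R\ge2$, the functions $\phi$ and $\sigma$ are pointwise $\cO_*(\log R)$ after subtracting a random constant.

Let $\A'$ be any copy of $\A$ on the same probability space, with corrector $\phi'$. On the event that $\A=\A'$ in $B_R(x)$, the difference $\phi-\phi'$ is $\A$-harmonic in this ball. If $j\ge1$ and $R\ge4e^j$, De Giorgi's estimate gives on this event
\begin{equation}\label{e:DG}
\max_{Q_x}|\phi_j-\phi_j'|=\cO\big((e^j/R)^c\log R\big).
\end{equation}

\subsection{The Gaussian field and its critical chaos}\label{ss:gauss}

Let $W$ be a standard $\R^2$-valued white noise, and let $\mathsf s(\xi)=\xi\cdot\Q\xi/(\xi\cdot\Ah\xi)^2$. The Gaussian analogue $\nabla\Gamma_j*\Q^{1/2}W$ of $\phi_j$ has spectral density $\mathsf s\,\vartheta_j^2$. The derivative of this density in $j$ is the Fourier transform of $k(e^{-j}\cdot)$, where
\[
k=-2\,\Q:\nabla^2(\Gamma_0*\kappa)\in C_c^\infty(B_1),\qquad k(0)=\frac1{4\pi^2}\int_{S^1}\mathsf s=\g .
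\]
Let $(\Phi_{s,t})_{s<t}$ be a continuous centered Gaussian family, additive in the interval $[s,t]$ and independent over disjoint intervals, with
\[
\E[\Phi_{s,t}(x)\Phi_{s,t}(x')]=\int_s^tk(e^{-v}(x-x'))\,dv .
\]
The field $\Phi_{s,t}$ is smooth and has range of dependence $e^t$. The fields $\Phi_{s,\infty}$ are defined up to constants, and $\Phi_{-\infty,\infty}$ solves \eqref{e:gff} in law.

We call $\Phi_{j,j+1}$, for $j$ an integer, the $j$-th \emph{layer}. For integer $s\ge0$, let $\Phi^*_{s,t}(x)$ be the sum over the layers of $\Phi_{s,t}$ of their maxima on $Q_x$; the last layer is truncated at $t$. The oscillation of the $j$-th layer on a cell has Gaussian tails on the scale $e^{-j}$. Hence, for bounded $\lambda\ge0$,
\begin{equation}\label{e:gmom}
\E\exp(\lambda\Phi^*_{s,t}(x))\le C\exp(\lambda^2\g(t-s)/2).
\end{equation}

Now let $\g=1$ and $X_t=\Phi_{-t,0}$. By Lemma~\ref{l:chaos}, the signed measures $(2t-X_t)e^{2X_t-2t}\,dy$ on $\square_1$ converge weakly in probability to a finite nonnegative measure $Z^0$. The averages $\bar X_t=\fint_{\square_1}X_t$ converge in $L^2$ to a limit $\bar X$. We define
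\begin{equation}\label{e:Z}
dZ=\exp\Big(2\Phi_{0,\infty}-2\fint_{\square_1}\Phi_{0,\infty}-2\bar X\Big)\,dZ^0 .
\end{equation}

\section{Localization and Gaussian couplings}\label{s:coup}

The normalization $\g=1$ is used in this section only in Lemma~\ref{l:step}.

\subsection{Localization of the commutator}

Let $\A'$ be a copy of $\A$, and set $w=\phi-\phi'$. The fields $\nabla^\perp w$ and $J=\A(p+\nabla\phi)-\A'(p+\nabla\phi')$ are divergence free. For $e\in\R^2$ we have $(\A-\Ah)e=\nabla^\perp\sigma^{(e)}-\A\nabla\phi^{(e)}$. Integrating by parts, we obtain for every compactly supported Lipschitz function $g$
\begin{multline}\label{e:ident}
\int g\,e\cdot(\Xi-\Xi')=\int\nabla g\cdot\big(\sigma^{(e)}\nabla^\perp w+\phi^{(e)}J\big)\\
+\int g\,(e+\nabla\phi^{(e)})\cdot(\A-\A')(p+\nabla\phi').
\end{multline}
This is the mechanism behind the locality of the commutator in \cite{DGO}.

\begin{lem}\label{l:loc}
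Let $R\ge2$, and let $g$ be a vector field supported in $B_R(z)$ with $|\nabla g|\le1/R$. Then $\Xi(g)-\E[\Xi(g)\,|\,\F(B_{2R}(z))]=\cO(\log^2R)$.
\end{lem}

\begin{proof}
Let $\A'$ be a conditionally independent copy of $\A$ given $\F(B_{2R}(z))$. The last term in \eqref{e:ident} vanishes, and $J=\A\nabla w$ in $B_{2R}(z)$. Caccioppoli's inequality gives $\|\nabla w\|_{L^2(B_R(z))}=\cO(\log R)$. With suitable additive constants, the norms of $\phi^{(e)}$ and $\sigma^{(e)}$ in $L^2(B_R(z))$ are $\cO(R\log R)$. Hence $\Xi(g)-\Xi'(g)=\cO(\log^2R)$. We conclude by conditioning on $\A$.
\end{proof}

\subsection{Coupling with white noise}

We use the following consequence of \cite[Theorem 1.1]{Za} and the Strassen--Dudley theorem. Consider a sum of independent centered vectors in $\R^2$, each bounded by $\tau$. For every $\lambda>0$, it can be coupled with a centered Gaussian vector of the same covariance so that their distance exceeds $\lambda$ with probability at most $Ce^{-c\lambda/\tau}$.

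\begin{lem}\label{l:coup}
The limit \eqref{e:Q} exists. For every large power $L$ of $8$, there is a coupling of $\A$ with i.i.d.\ standard Gaussian vectors $(v_z)_{z\in L\Z^2}$ with the following properties.
\begin{enumerate}
\item Each $v_z$ is a function of the restriction of $\A$ to $z+[1,L-1]^2$ and of an auxiliary variable. The auxiliary variables are independent of each other and of $\A$.
\item Suppose that $W$ is a white noise on the same space and that
\begin{equation}\label{e:vw}
v_z=\sqrt{1-L^{-2}}\,w_z+L^{-1}\eta_z,\qquad w_z=L^{-1}\int_{z+[0,L)^2}W,
\end{equation}
where the $\eta_z$ are i.i.d.\ standard Gaussians independent of $W$. Then
\[
\Xi(g)-(\Q^{1/2}W)(g)=\cO(L^{-c}+L/r)\qquad(r\ge L,\ g\in\T_r).
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: approximation by local variables.} The function $\E\,\Xi$ is periodic with mean zero, so $|\E\,\Xi(g)|\le C\|\Delta g\|_{L^1}\le C/r$. We may thus work with $\tilde\Xi=\Xi-\E\,\Xi$.

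For $M$ a power of $2$, let $\chi_y^M=\chi((\cdot-y)/M)$, $y\in M\Z^2$, be a smooth partition of unity with $\chi$ supported in $B_1$. Let $\E_y^M$ be the conditional expectation given $\F(B_{2M}(y))$, and let $\Xi^M(g)=\sum_y\E^M_y\tilde\Xi(g\chi_y^M)$. Then
\[
\Xi^{2M}(g)-\Xi^M(g)=\sum_{y'}\Big(\E_{y'}^{2M}\tilde\Xi(g\chi^{2M}_{y'})-\sum_y\E_y^M\tilde\Xi(g\chi_y^M\chi_{y'}^{2M})\Big).
\]
Let $2\le M\le r$. Each bracket is centered and $\F(B_{CM}(y'))$-measurable. By Lemma~\ref{l:loc} it is $\cO(r^{-1}\log^2M)$. At most $C(r/M)^2$ brackets are nonzero, so their sum is $\cO(M^{-1}\log^2M)$. When $M$ is comparable to $r$, Lemma~\ref{l:loc} also gives $\tilde\Xi(g)-\Xi^M(g)=\cO(r^{-1}\log^2r)$.

Set $\xi_y=\E_y^M\int\chi_y^M\tilde\Xi$, which is $\cO(M)$ by \eqref{e:clt}. Again by \eqref{e:clt}, replacing $g$ by $g(y)$ in the $y$-th term of $\Xi^M(g)$ makes a centered error $\cO(M^2/r^2)$. Summing over dyadic scales and over $y$, we get
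\begin{equation}\label{e:local}
\tilde\Xi(g)=\sum_{y\in M\Z^2}g(y)\cdot\xi_y+\cO(M^{-1/2}+M/r).
\end{equation}

\emph{Step 2: the covariance.} Let $\Q_M=M^{-2}\sum_y\E[\xi_0\otimes\xi_y]$. This matrix is symmetric, and the sum has a bounded number of nonzero terms. By \eqref{e:local},
\[
\var\,\Xi(g)=\int g\cdot\Q_Mg+O(M^{-1/2}+M/r).
\]
Taking $r=M^2$ and comparing $M$ with $2M$, we find $|\Q_M-\Q_{2M}|\le CM^{-1/2}$. Thus $\Q_M=\Q+O(M^{-1/2})$ for some $\Q$, and \eqref{e:Q} holds.

\emph{Step 3: the coupling.} Let $L=M^3$, and tile the plane by squares $S$ of side $M^2$. Let $T_S$ be the sum of the $\xi_y$ with $y\in S$ at distance at least $3M$ from $\partial S$. The $T_S$ are i.i.d., centered, of size $\cO(M^2)$, and have covariance $M^4(\Q+O(M^{-1/2}))$. Let $S_z$ be $L^{-1}$ times the sum of the $T_S$ over the tiles of $z+[0,L)^2$. The omitted sites $y$ form a proportion $O(1/M)$ of all sites. Hence \eqref{e:local} gives
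\[
\tilde\Xi(g)=L\sum_zg(z)\cdot S_z+\cO(M^{-1/2}+L/r).
\]

The vector $S_z$ is a sum of $M^2$ independent centered terms of size $\cO(1/M)$. We truncate them at $M^{-1/2}$, recenter, and apply Zaitsev's theorem with $\lambda=M^{-1/4}$. This couples $S_z$ with a standard Gaussian $v_z$ so that $S_z-\Q^{1/2}v_z=\cO(L^{-c})$. We realize the coupling with an auxiliary variable, independently for each $z$, which gives (1).

The families $(S_z-\Q^{1/2}v_z)_z$ and $(v_z-w_z)_z$ are each i.i.d., centered and $\cO(L^{-c})$. Since $L^2\sum_z|g(z)|^2\le C$, we may replace $S_z$ by $\Q^{1/2}w_z$ at a cost $\cO(L^{-c})$. Finally, $L\sum_zg(z)\cdot w_z-W(g)=\cO(L/r)$. This proves (2).
\end{proof}

The next coupling is crude, but it covers all scales at once.

\begin{lem}\label{l:weak}
For every large real $j$, the fields $\phi_j$ and $\Phi_{0,j}$ can be coupled so that $E_x=\max_{Q_x}|\phi_j-\Phi_{0,j}|$ satisfies, for all $x$,
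\begin{equation}\label{e:weak}
\E\exp(j^{1/5}E_x)\le\exp(Cj^{9/10}).
\end{equation}
Consequently, for bounded $\lambda\ge0$,
\begin{equation}\label{e:mom}
\E\exp\big(\lambda\max_{Q_x}\phi_j\big)\le\exp\big(\lambda^2\g j/2+Cj^{9/10}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $i=j^{1/10}$, and apply Lemma~\ref{l:coup} with $L$ comparable to $e^{i/2}$. Realize $\Phi_{0,j}$ by applying the Fourier multiplier $(\vartheta_j^2-\vartheta_0^2)^{1/2}$ to the solution of \eqref{e:gff}. Then $\phi_j-\Phi_{0,j}=\phi_i+R_1+R_2$, where
\[
R_1=\nabla(\Gamma_j-\Gamma_i)*\Q^{1/2}W-\Phi_{0,j},\qquad R_2=\nabla(\Gamma_j-\Gamma_i)*(\Xi-\Q^{1/2}W).
\]

The Gaussian field $R_1$ has spectral density at most $\mathsf s\,(\vartheta_i^2-\vartheta_0^2+2\vartheta_i(1-\vartheta_i))$. Its variance is thus at most $Ci$, and its derivatives have bounded variance. With \eqref{e:crude}, this gives $\max_{Q_x}(|\phi_i|+|R_1|)=\cO_*(i)$. The exponential moment of this quantity of order $2j^{1/5}$ is at most $\exp(Cj^{9/10})$.

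The variable $\max_{Q_x}|R_2|$ is $\cO_*(j)$ by \eqref{e:clt}, and $\cO(je^{-ci})$ by Lemma~\ref{l:coup}. It exceeds $1$ with probability at most $\exp(-e^{ci})$, and its exponential moment of order $4j^{1/5}$ is at most $\exp(Cj^4)$. By the Cauchy--Schwarz inequality, its exponential moment of order $2j^{1/5}$ is at most $C\exp(2j^{1/5})$. This proves \eqref{e:weak}.

H\"older's inequality with exponent $1+j^{-1/10}$ and \eqref{e:gmom} give \eqref{e:mom}.
\end{proof}

\subsection{Making one scale independent}

The factor $e^{-2j}\omega(V_x)$ in the next lemma is the weight of a cell in the competition for the maximum.

\begin{lem}\label{l:step}
Let $\g=1$. There exists $c_0>0$ such that the following holds for every large integer $j$. One can couple
\[
\psi=\phi_{j+1}\qquad\text{and}\qquad\psi'=\phi'_j+\Phi_{j,j+1},
\]
where $\phi'$ is a copy of $\phi$ independent of $\Phi_{j,j+1}$, in such a way that for all $N\ge e^{j/2}$,
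\begin{equation}\label{e:step}
N^{-2}\sum_{x\in\LL_N}\E\big[(1+e^{-2j}\omega(V_x))\1_{\{x\text{ is bad}\}}\big]\le e^{-c_0j}.
\end{equation}
Here $V_x=\max_{Q_x}\max(\psi,\psi')$, and $x$ is called bad if $\max_{Q_x}|\psi-\psi'|>e^{-c_0j}$.
\end{lem}

\begin{proof}
\emph{Step 1: the white noises.} Let $W'$ and $W''$ be independent white noises. Consider the Fourier multipliers $A=\vartheta_j/\vartheta_{j+1}$ and $B=\sqrt{1-A^2}$. Then $W=AW'+BW''$ is a white noise, and
\begin{equation}\label{e:split}
\nabla\Gamma_{j+1}*\Q^{1/2}W=\nabla\Gamma_j*\Q^{1/2}W'+\Phi_{j,j+1},
\end{equation}
where $\Phi_{j,j+1}:=\nabla\Gamma_{j+1}*\Q^{1/2}BW''$ has the required law. Each component of $W-W'$ has spectral density $2(1-A)$, which decays rapidly for $|\xi|\ge e^{-j}$. Hence $W-W'$ is a smooth field of size $\cO(e^{-j})$.

\emph{Step 2: the environments.} Let $L$ be a power of $8$ comparable to $e^{j/100}$. Define $w_z$ and $w'_z$ from $W$ and $W'$ as in \eqref{e:vw}, and set $s_z=\sqrt{L^2-1}\,(w_z-w_z')$. Given $(W',W'')$, and independently for each $z$, we draw standard Gaussians $\eta_z$ and $\eta_z'$ from a maximal coupling of $\eta_z+s_z$ with $\eta_z'$. Define $v_z$ and $v_z'$ by \eqref{e:vw}. Then $v_z=v_z'$ whenever $\eta_z'=\eta_z+s_z$. The ratio of the Gaussian densities gives
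\begin{equation}\label{e:TV}
\P[v_z\ne v_z'\,|\,W',W'',\eta]\le|s_z|(|\eta_z|+|s_z|).
\end{equation}
The same bound holds with $\eta'$ in place of $\eta$.

Tile the plane by \emph{blocks} of side $L^4$. For a block $b$, let $b^-$ be the set of its points at distance at least $1$ from its boundary. In the coupling of Lemma~\ref{l:coup}, the pairs $(\A|_{b^-},(v_z)_{z\in b})$ are independent as $b$ varies. Given $v$, the restrictions $\A|_{b^-}$ are therefore independent, and the law of each depends only on $(v_z)_{z\in b}$.

We sample these restrictions given $v$, and those of a second field $\A'$ given $v'$, using the same fresh randomness for both. We then complete $\A$ and $\A'$ according to their conditional laws. In this way:
\begin{itemize}
\item $(\A,v)$ and $(\A',v')$ both have the law given by Lemma~\ref{l:coup};
\item given all the Gaussian variables, the law of $\A$ depends only on $v$, and that of $\A'$ only on $v'$;
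\item $\A=\A'$ in $b^-$ whenever $v=v'$ on $b$.
\end{itemize}
The array $v'$ is independent of $W''$. Thus $\A'$ is independent of $\Phi_{j,j+1}$, as required.

\emph{Step 3: the difference.} Let $e^i=L^2$. By \eqref{e:phij}, \eqref{e:split}, and Lemma~\ref{l:coup} applied to the scales between $e^i$ and $e^{j+1}$, we have, uniformly on each cell,
\[
\psi-\psi'=\phi_i-\phi_i'+\nabla\Gamma_i*\Q^{1/2}(W'-W)+\cO(jL^{-c}).
\]
The convolution is $\cO(L^2e^{-j})$. If $\A=\A'$ in $B_{L^3}(x)$, then \eqref{e:DG} bounds $\phi_i-\phi_i'$ on $Q_x$ by $\cO(L^{-c}\log L)$. For small $c_0$, a bad $x$ therefore falls in one of three cases:
\begin{enumerate}
\item $x$ is within distance $2L^3$ of the boundary of its block;
\item $v\ne v'$ somewhere in its block;
\item an event of probability at most $\exp(-e^{cj})$ occurs.
\end{enumerate}

\emph{Step 4: the weighted estimate.} We apply \eqref{e:gmom} and \eqref{e:mom} with $\lambda=2$, $2+1/j$ and $5$. This gives
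\[
\E\,\omega(V_x)\le\exp(2j+Cj^{9/10}),\qquad\E\,\omega(V_x)^2\le e^{Cj}.
\]
Case (1) concerns a deterministic proportion $O(1/L)$ of $\LL_N$, so it contributes at most $e^{-cj}$ to \eqref{e:step}. Case (3) is negligible by the Cauchy--Schwarz inequality.

For case (2), we bound $\omega(V_x)$ by $\omega(\max_{Q_x}\psi)+\omega(\max_{Q_x}\psi')$. For the first term, we condition on $(W',W'',\eta,\A)$. This determines $\psi$, and \eqref{e:TV} remains valid. Outside an event of probability $C\exp(-cL^2)$, we have $|\eta_z|\le L$ and $|s_z|\le L^3e^{-j}$ at all $L^6$ sites $z$ of the block. That event is negligible as in case (3). On its complement, the conditional probability of case (2) is at most $CL^{10}e^{-j}\le e^{-j/2}$. For the second term, we condition on $(W',W'',\eta',\A')$ instead.

The unweighted term in \eqref{e:step} is treated in the same way. Decreasing $c_0$ completes the proof.
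\end{proof}

\section{Replacement of the large scales}\label{s:replace}

In this section and the next one, $\g=1$.

\subsection{First-moment estimates}

Let $n=\log N$ be large and $\mu=m_n/n$. For $0\le s\le n$, set
\[
Y_s(x)=\mu s-\Phi_{n-s,n}(x),\qquad\zeta(s)=(1+\min(s,n-s))^{1/20}.
\]
For each $x$, the process $Y(x)$ is a Brownian motion with drift $\mu$. For $1\le A\le n$, define
\[
\cG_A=\{Y_s(x)\ge-A-\zeta(s)\text{ for all }s\le n\text{ and }x\in\square_N\}.
\]

We use the following case of \cite[Theorem 1.1]{Ac}. Let $X$ be a continuous centered Gaussian field on $\square_1$, and let $t\ge1$. Suppose that its covariance is within $C$ of $\min(t,\log|y-y'|^{-1})$, and that $\E|X(y)-X(y')|^2\le Ce^t|y-y'|$ when $|y-y'|\le e^{-t}$. Then
\begin{equation}\label{e:Ac}
\P[|\max X-m_t|\ge\lambda]\le C'e^{-c\lambda}\qquad(\lambda\ge0).
\end{equation}
This applies to $\Phi_{n-t,n}(N\cdot)$, and $m_t\le\mu t+C$ for $1\le t\le n$. By L\'evy's reflection argument, taking also the supremum over $s\le t$ at most doubles the upper tail. Summing over integer $t$ and $t=n$, we find
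\begin{equation}\label{e:barrier}
\P[\cG_A^c]\le Ce^{-cA}.
\end{equation}

Next, let $0\le s<t\le n$ with $T=t-s\ge1$, and condition on $Y_s(x)=a$. Consider the density of $Y_t(x)$ at $b$, restricted to the event that $Y(x)\ge-A-\zeta$ on $[s,t]$. By \eqref{e:ballot} in the appendix and $\mu^2/2\ge2-\frac32\frac{\log n}n$, this density is at most
\begin{equation}\label{e:dens}
C\big(A+|a|+|b|+\zeta(s)+\zeta(t)\big)^2\Big(\frac{n^{T/n}}T\Big)^{3/2}\exp\Big(-2T+\mu(b-a)-\frac{(b-a)^2}{2T}\Big).
\end{equation}
By convexity, $n^{T/n}\le2T$ for $1\le T\le n$.

We call the $j$-th layer \emph{regular at} $x$ if $|\nabla\Phi_{j,j+1}|\le e^{-7j/8}$ on $B_{2e^j}(x)$. This fails with probability at most $C\exp(-ce^{j/4})$. If all layers $j\ge j_0$ of $\Phi_{j_0,n}$ are regular at $x$, then
\begin{equation}\label{e:reg}
\Phi^*_{j_0,n}(x)\le\Phi_{j_0,n}(x)+Ce^{-7j_0/8}.
\end{equation}

\begin{lem}\label{l:first}
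Let $1\le\ell\le n$ be an integer. Let $(V_x)_{x\in\LL_N}$ be random variables in $[-\infty,\infty)$ that are independent of the layers above $\ell$, and set $\mathsf w=N^{-2}\sum_x\E\,\omega(V_x)$. Then
\[
\P\big[\cG_A,\ \Phi^*_{\ell,n}(x)+V_x\ge m_n\text{ for some }x\big]\le C(A+\ell)^Ce^{-2\ell}\,\mathsf w .
\]
If we also require some layer $j\ge j_0$ to be irregular at $x$, where $j_0\ge\ell$, then the bound becomes $CA^Ce^{-2j_0}\mathsf w$.
\end{lem}

\begin{proof}
Let $1\le j\le n$, and let $V$ be independent of the layers above $j$. We claim that
\begin{multline}\label{e:one}
\P\big[Y(x)\ge-A-\zeta\text{ on }[0,n-j],\ Y_{n-j}(x)\le V-\mu j\big]\\
\le C(A+j)^CN^{-2}e^{-2j}\,\E\,\omega(V).
\end{multline}
The last condition on $Y$ means that $\Phi_{j,n}(x)+V\ge m_n$. For $j>n-1$, the claim is an exponential Markov inequality. Otherwise, we integrate \eqref{e:dens} over $-A-\zeta(n-j)\le b\le V-\mu j$. Replacing $\mu$ by $2$ costs a power of $A+j$, since $e^{(2-\mu)T}\le(2T)^{3/4}$ for $1\le T\le n$. This proves \eqref{e:one}.

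If all layers are regular at $x$, we use \eqref{e:reg} and \eqref{e:one} with $j=\ell$. Otherwise, let $j$ be the largest irregular layer. We apply \eqref{e:one} at level $\min(j+1,n)$. For $V$ we take $V_x+C+\Phi^*_{\ell,\min(j+1,n)}(x)$ if layer $j$ is irregular, and $-\infty$ if it is not. By \eqref{e:gmom} and the Cauchy--Schwarz inequality,
\[
\E\,\omega(V)\le Ce^{Cj}\exp(-ce^{j/4})\,\E\,\omega(V_x).
\]
Summing over $j$ and $x$ gives both bounds.
\end{proof}

\subsection{Proof of Proposition~\ref{p:replace}}

Fix an integer $K\ge1$ and set $n^+=\lceil n\rceil+K$. For integers $j\le n^+$, let $\psi^j=\phi_j+\Phi_{j,n^+}$, with independent summands. By \eqref{e:crude}, the oscillation of $\phi-\psi^{n^+}=\rho_{n^+}*\phi$ over $\square_N$ is $\cO(e^{-K})$. The same is true of $\Phi_{n^+,\infty}$. It therefore suffices to prove the following, with constants that may depend on $K$:
\begin{equation}\label{e:chain}
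d_{\mathrm{LP}}\big(\M_N(\psi^j),\M_N(\psi^{j+1})\big)\le C\exp(-cj^{9/10})\qquad(j<n^+).
\end{equation}
Indeed, we can then sum over $j\ge\ell$ and let $N$, $\ell$ and $K$ tend to infinity in this order.

We may assume that $j$ is large. Below, Lemma~\ref{l:first} and \eqref{e:barrier} are used with $n^+$ in place of $n$, with $A=j$, and with $V_x=-\infty$ for $x\notin\LL_N$.

We first prove a lower bound on the maximum. Couple $\phi_j$ with $\Phi_{0,j}$ as in Lemma~\ref{l:weak}, independently of $\Phi_{j,n^+}$. By \eqref{e:Ac}, we have $\max_{\square_N}\Phi_{0,n^+}\ge m_n-j^{9/10}$ except with probability $C\exp(-cj^{9/10})$. By \eqref{e:weak}, $\P[E_x>j^{9/10}]\le\exp(-cj^{11/10})$. Hence
\[
\E\big[\omega(\max_{Q_x}\Phi_{0,j})\1_{\{E_x>j^{9/10}\}}\big]\le\exp(-cj^{11/10}).
\]
By Lemma~\ref{l:first}, except with probability $Ce^{-cj}$, the field $\Phi_{0,n^+}$ does not reach $m_n-j^{9/10}$ in any cell with $E_x>j^{9/10}$. We conclude that
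\begin{equation}\label{e:lower}
\P\big[\max_{\square_N}\psi^j<m_n-2j^{9/10}\big]\le C\exp(-cj^{9/10}).
\end{equation}

Now couple $\psi^{j+1}=\psi+\Phi_{j+1,n^+}$ and $\psi^j=\psi'+\Phi_{j+1,n^+}$ by Lemma~\ref{l:step}, with $\Phi_{j+1,n^+}$ independent of that coupling. By Lemma~\ref{l:first} and \eqref{e:step}, the probability that one of the two fields reaches $m_n-3j^{9/10}$ in a bad cell is at most
\[
Ce^{-cj}+Cj^C\exp(Cj^{9/10}-c_0j).
\]
In view of \eqref{e:lower}, the maxima of $\psi^j+f(\cdot/N)$ and $\psi^{j+1}+f(\cdot/N)$ are thus both attained in good cells, except with probability $C\exp(-cj^{9/10})$. They then differ by at most $e^{-c_0j}$.

Finally, \eqref{e:step}, \eqref{e:crude} and the Cauchy--Schwarz inequality give $\E\fint_{\square_N}|\psi-\psi'|\le Ce^{-cj}$. This controls the difference of the averages and proves \eqref{e:chain}. \qed

\section{Convergence of the maximum}\label{s:max}

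We now prove Proposition~\ref{p:decor}. Constants may depend on $\ell$. Let $\psi=\phi_\ell+\Phi_{\ell,n}$. By scaling, we may assume that $\Phi_{n-s,n}(x)=X_s(x/N)$. The field $\Phi_{n,\infty}(N\cdot)$ is independent of $\psi$ and has the law of $\Phi_{0,\infty}$. Conditioning on it and recalling \eqref{e:Z}, we are reduced to proving that $Z^0\ne0$ almost surely and that
\begin{equation}\label{e:goal}
\P[\M_N(\psi)\le0]\to\E\exp\Big(-\beta_\ell\int e^{2f-2\bar X}\,dZ^0\Big)\qquad\text{for all }f\in C(\square_1).
\end{equation}

The variables $\M_N(\psi)$ are tight. The upper bound follows from Lemma~\ref{l:first}. For the lower bound, we use \eqref{e:Ac} and evaluate $\psi$ at a maximizer of $\Phi_{\ell,n}$, which is independent of $\phi_\ell$.

Fix $H\ge2$, and let $r$ be a large integer. We call an event \emph{typical} if its probability tends to $1$ as $N\to\infty$ and then $r\to\infty$. Throughout, $r$ is large given $H$, and $N$ is large given $r$. Constants may depend on $H$.

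\subsection{The high points}

On $Q_x$, let $D_x=\E[\phi_\ell\,|\,\F(B_{e^r}(x))]$. By \eqref{e:DG}, $\max_{Q_x}|\phi_\ell-D_x|=\cO(e^{-cr})$. Set
\[
V_x=\max_{Q_x}(D_x+\Phi_{\ell,2r}),\qquad\psi_x=\Phi_{2r,n}(x)+V_x,\qquad U_x=\max_{Q_x}\max(\phi_\ell,D_x).
\]
The exponential moments of $U_x$ are bounded uniformly in $r$. Both $\psi_x$ and $\max_{Q_x}\psi$ are at most $\Phi^*_{\ell,n}(x)+U_x$. We say that $x\in\LL_N$ is \emph{high} if this last quantity is at least $m_n-H$. We tile the plane by \emph{boxes} of side $\lceil e^{3r/2}\rceil$.

\begin{lem}\label{l:high}
Typically, every high $x$ has the following properties.
\begin{enumerate}
\item Its box is contained in $\square_N$, and $x$ is at distance at least $3e^r$ from the boundary of this box.
\item We have $\max_{Q_x}|\phi_\ell-D_x|\le1/r$, and all layers $j\ge r$ are regular at $x$.
\item We have $2r^{1/4}\le Y_t(x)\le\frac12r^{3/5}$ for $t\in\{r,n-2r,n-r\}$.
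\item We have $Y(x)\ge2\zeta$ on $[r,n-r]$.
\end{enumerate}
\end{lem}

\begin{proof}
Properties (1) and (2) follow from \eqref{e:barrier} and Lemma~\ref{l:first}. For the conditions on the position and on $D_x$, we take $U_x+H$ on the exceptional event and $-\infty$ otherwise, so that $\mathsf w\to0$.

For the same reasons, we may fix $A$ and $j_0$ large, work on $\cG_A$, and assume that all layers $j\ge j_0$ are regular at high points. Such points then satisfy
\begin{equation}\label{e:highpath}
Y(x)\ge-A-\zeta\text{ on }[0,n-j_0],\qquad Y_{n-j_0}(x)\le C+U_x+\Phi^*_{\ell,j_0}(x).
\end{equation}
The right side of the last inequality is independent of the path, and has bounded exponential moments. By \eqref{e:one}, the expected number of $x$ satisfying \eqref{e:highpath} is bounded uniformly in $N$ and $r$.

Let $t$ be one of the three times in (3). We apply \eqref{e:dens} on $[0,t]$ and on $[t,n-j_0]$. One of these intervals has length between $r/2$ and $2r$. It provides a factor $r^{-3/2}$ and a Gaussian factor on the scale $\sqrt r$. The expected number of $x$ satisfying \eqref{e:highpath} and $Y_t(x)\in da$ is therefore at most
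\[
Cr^{-3/2}(|a|+r^{1/20})^4e^{-|a|/\sqrt r}\,\1_{\{a\ge-Cr^{1/20}\}}\,da .
\]
The integral of this bound outside $[2r^{1/4},\frac12r^{3/5}]$ is $O(r^{-1/4})$. This proves (3).

Finally, condition on values of $Y_r$ and $Y_{n-r}$ in this range. By \eqref{e:ballot2}, the probabilities of staying above $-A-\zeta$ and above $2\zeta$ on $[r,n-r]$ have ratio $1+O(r^{-1/5})$. Hence the expected number of $x$ that satisfy \eqref{e:highpath} and (3), but not (4), is $O(r^{-1/5})$.
\end{proof}

Let $\cL_x$ be the event that all of the following hold:
\begin{itemize}
\item $x$ satisfies property (1), and is the lexicographically first maximizer of $V$ in its box;
\item the layers $r\le j<2r$ are regular at $x$;
\item $r^{1/4}\le V_x-4r\le r^{3/5}$;
\item $V_x-\Phi_{j,2r}(x)-2j\ge(1+j)^{1/20}$ for all real $j\in[r,2r]$.
\end{itemize}
This event is independent of the layers above $2r$. Let $\cH=\sigma(X_s,\ s\le r)$. For an $\cH$-measurable continuous function $u$ on $\square_1$ with $|u|\le H-1$, let $I_x(u)$ be the indicator of the event
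\[
\cL_x\cap\big\{r^{1/4}\le Y_r(x)\le r^{3/5},\ \ Y(x)\ge\zeta\text{ on }[r,n-2r],\ \ u(x/N)\le\psi_x-m_n\le H\big\}.
\]
The conditions on $V_x$ are related to the path by the identity
\begin{equation}\label{e:path}
Y_{n-j}(x)=V_x-\Phi_{j,2r}(x)-\mu j-(\psi_x-m_n)\qquad(r\le j\le2r).
\end{equation}

Take $u=\bar X_r-f$ and $\eps\in(0,1/2)$. Let $\mathcal E_H$ be the event that $|u|\le H/4$ and that $\Phi^*_{\ell,n}(x)+U_x<m_n+H$ for all $x$. By Lemma~\ref{l:first}, $\P[\mathcal E_H]\to1$ as $H\to\infty$, uniformly in $r$ and $N$. We claim that on the intersection of $\mathcal E_H$ with a typical event,
\begin{equation}\label{e:sandwich}
\sum_xI_x(u-\eps)=0\ \Longrightarrow\ \M_N(\psi)\le0\ \Longrightarrow\ \sum_xI_x(u+\eps)=0 .
\end{equation}

Indeed, $\fint_{\square_N}\psi-\bar X_r$ is typically small. This follows from the ergodic theorem for $\phi_\ell$ and from $\var\fint_{\square_N}\Phi_{\ell,n-r}\le Ce^{-2r}$. At high points, $|\psi_x-\max_{Q_x}\psi|\le2/r$ by property (2). This gives the second implication.

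For the first one, suppose that $\M_N(\psi)>0$, with the maximum attained in $Q_{x^*}$. Then $x^*$ is high. By regularity, $\Phi_{2r,n}$ oscillates by at most $Ce^{-r/4}$ on the box of $x^*$. The first maximizer $x$ of $V$ in this box therefore satisfies $\psi_x-m_n\ge u(x/N)-\eps$. In particular $x$ is high. Lemma~\ref{l:high} and \eqref{e:path} now give $I_x(u-\eps)=1$.

\subsection{The conditional first moment}

Let $T=n-3r$. Given $Y_r(x)=a$, let $q(a,b)$ be the density of $Y_{n-2r}(x)$ at $b$, restricted to the event that $Y(x)\ge\zeta$ on $[r,n-2r]$. We have $e^{-\mu^2T/2}\sim n^{3/2}e^{-2T}$ as $N\to\infty$. By \eqref{e:ballot2}, uniformly for $a,b\in[\frac12r^{1/4},2r^{3/5}]$,
\[
q(a,b)=(1+O(r^{-1/5}))\sqrt{2/\pi}\,N^{-2}e^{6r}\,ab\,e^{2(b-a)} .
\]
By \eqref{e:path}, on the event that $a=Y_r(x)\in[r^{1/4},r^{3/5}]$,
\[
\E[I_x(u)\,|\,\cH]=\E\Big[\1_{\cL_x}\int_{u(x/N)}^Hq(a,V_x-2r\mu-t)\,dt\ \Big|\ \cH\Big].
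\]
Define the deterministic number
\[
b_r=\frac{e^{4r}}{\sqrt{2\pi}}\ \operatorname*{average}_{x\text{ in a box}}\ \E\big[(V_x-4r)e^{2(V_x-4r)}\1_{\cL_x}\big],
\]
where the box is contained in $\square_N$. It does not depend on $N$, $H$ or $u$. Let $Z_r$ be the measure $(2r-X_r)e^{2X_r-2r}\,dy$, restricted to the set where $r^{1/4}\le2r-X_r\le r^{3/5}$. Summing over $x$ gives a Riemann sum. We obtain
\begin{equation}\label{e:mean}
\Pi(u):=\sum_x\E[I_x(u)\,|\,\cH]=(1+O(r^{-1/5}))\,b_r\int(e^{-2u}-e^{-2H})\,dZ_r+o(1),
\end{equation}
where $o(1)$ tends to $0$ in probability as $N\to\infty$.

\subsection{Poisson approximation}

Write $I_x=I_x(u)$ and $R=2e^{n-r}$. Given $\cH$, the variable $I_x$ is independent of the family $\{I_{x'}:|x-x'|>R\}$. The Chen--Stein bound \cite[Theorem 1]{AGG} then states that
\begin{equation}\label{e:CS}
\Big|\P\Big[\sum_xI_x=0\,\Big|\,\cH\Big]-e^{-\Pi(u)}\Big|\le\sum_{|x-x'|\le R}\E[I_x|\cH]\,\E[I_{x'}|\cH]+\sum_{0<|x-x'|\le R}\E[I_xI_{x'}|\cH].
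\end{equation}
We show that the expectation of the right side tends to $0$ as $N\to\infty$ and then $r\to\infty$.

Let $V_x'=\max_{Q_x}D_x+\Phi^*_{\ell,r}(x)$. By \eqref{e:gmom}, $\E\,\omega(V_x')\le Cr^2e^{2r}$. By \eqref{e:reg} and \eqref{e:path}, the event $\{I_x=1\}$ is contained in
\[
J_x=\big\{Y(x)\ge\zeta/2\text{ on }[r,n-r],\ \ Y_{n-r}(x)\le V_x'-\mu r+H+1\big\}.
\]
Let $j$ be an integer in $[r,n-r]$, or let $j=n-r$. Condition on the layers above $j$, and set $a=Y_{n-j}(x)$. We use \eqref{e:dens} on $[n-j,n-r]$, or Markov's inequality if $j=r$. This gives
\begin{equation}\label{e:cond}
\P[J_x\,|\,\text{layers above }j]\le Cr^Ce^{-2j}a^2e^{-\mu a}\1_{\{a\ge\zeta(n-j)/2\}}\le Cr^Ce^{-2j}e^{-\zeta(n-j)/2}.
\end{equation}
For $j=n-r$, the variable $a$ is Gaussian with mean $\mu r$ and variance $r$. Integrating the first bound gives $\sum_x\P[J_x]\le Cr^C$. By the second bound, the first sum in \eqref{e:CS} has expectation at most $Cr^Ce^{-\zeta(r)/2}$.

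If $x\ne x'$ and $I_x=I_{x'}=1$, then $x$ and $x'$ lie in different boxes, so $|x-x'|\ge6e^r$. Suppose that $6e^j\le|x-x'|<6e^{j+1}$ for an integer $j\in[r,n-r]$. Given the layers above $j$, the events $J_x$ and $J_{x'}$ are independent. By \eqref{e:cond}, the second sum in \eqref{e:CS} has expectation at most
\[
Cr^C\sum_x\P[J_x]\sum_{r\le j\le n-r}e^{-\zeta(n-j)/2}\le Cr^C\sum_{j\ge r}\exp(-\tfrac12j^{1/20}).
\]
Both bounds tend to $0$ as $r\to\infty$.

\subsection{Conclusion}

Let $\mathcal Z_r=\int e^{2f-2\bar X_r}dZ_r$. By Lemma~\ref{l:chaos}, $\mathcal Z_r$ converges in probability to $\mathcal Z=\int e^{2f-2\bar X}dZ^0$. We combine \eqref{e:sandwich}, \eqref{e:mean} and \eqref{e:CS}, and let $H$ be large. For every $\eps>0$, as $r\to\infty$,
\begin{multline*}
\E\exp(-e^{4\eps}b_r\mathcal Z_r)-o(1)\le\liminf_{N\to\infty}\P[\M_N(\psi)\le0]\\
\le\limsup_{N\to\infty}\P[\M_N(\psi)\le0]\le\E\exp(-e^{-4\eps}b_r\mathcal Z_r)+o(1).
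\end{multline*}

Let $\beta_\ell\in[0,\infty]$ be a subsequential limit of $b_r$. If $\beta_\ell=\infty$, then the upper limit above is at most $\P[Z^0=0]$ for every $f$. This probability is less than $1$ by Lemma~\ref{l:chaos}, which contradicts tightness when $f$ is a large negative constant. So $\beta_\ell<\infty$, and \eqref{e:goal} follows by letting $\eps\to0$.

Taking for $f$ a large positive constant and using tightness again, we see that $\beta_\ell>0$ and that $Z^0\ne0$ almost surely. \qed

\section{The homogenization error in the uniform norm}\label{s:sol}

\begin{proof}[Proof of Corollary~\ref{c:sol}]
Let $n=|\log\eps|$. We normalize the correctors and the flux correctors so that their convolutions with $\rho_n$ vanish at the origin. With summation over $i$, the function
\[
w=u_\eps-u_{\mathsf h}-\eps\phi^{(e_i)}(\cdot/\eps)\,\partial_iu_{\mathsf h}
\]
solves
\[
-\nabla\cdot\A(\cdot/\eps)\nabla w=\eps\nabla\cdot\big((\phi^{(e_i)}\A)(\cdot/\eps)\nabla\partial_iu_{\mathsf h}-\sigma^{(e_i)}(\cdot/\eps)\nabla^\perp\partial_iu_{\mathsf h}\big).
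\]
By Lemma~\ref{l:weak} and \eqref{e:crude}, each $L^q(\P)$ norm of $\phi(y/\eps)$ and of $\sigma(y/\eps)$ is at most $C_q(n^{9/10}+|y|)$. Moreover $|\nabla^iu_{\mathsf h}(y)|\le C(1+|y|)^{-1-i}$ for $i=1,2$. Meyers' estimate, for exponents $q_1<2<q_2$ close to $2$, gives
\[
\E\|w\|_{L^\infty}\le C\,\E\big[\|\nabla w\|_{L^{q_1}}+\|\nabla w\|_{L^{q_2}}\big]\le C\eps n^{9/10}.
\]
It remains to study $n^{-1}\sup_y|\phi^{(\nabla u_{\mathsf h}(y))}(y/\eps)|$.

For a fixed $p$ and a fixed square $S$, we have in probability
\[
n^{-1}\max_S|\phi^{(p)}(\cdot/\eps)|\to2\sqrt{\g(p)}.
\]
The upper bound follows from \eqref{e:mom} and a union bound, even if $\g(p)=0$. The lower bound follows from Theorem~\ref{t:main}, since the average over the square is $o(n)$. We cover a large ball by finitely many small squares. On each of them we replace $\nabla u_{\mathsf h}$ by a constant, using that $p\mapsto\phi^{(p)}$ is linear.

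Finally, by \eqref{e:mom} and \eqref{e:crude}, the maximum of $|\phi(\cdot/\eps)|$ on the unit square at $y$ has $L^3(\P)$ norm at most $C(n+|y|)$. Summing third moments and using the decay of $\nabla u_{\mathsf h}$, we see that the region $|y|\ge R$ is negligible as $R\to\infty$.
\end{proof}

\appendix

\section{Technical lemmas}

Let $\P^T_{a,b}$ be the law of the Brownian bridge from $a$ to $b$ in time $T$. Set $\tau(s)=2s(T-s)/T$, which lies between $\min(s,T-s)$ and twice this number. Estimates of the following type go back to \cite{Br}.

\begin{lem}[Bridges above a curve]\label{l:bridge}
Fix $\theta\in\R$. For $1\le q\le T$ and $|a|,|b|\le q^{2/3}$,
\[
\P^T_{a,b}\big[Y_s\ge\theta(q+\tau(s))^{1/20}\text{ for all }s\big]=(1-e^{-2a'b'/T})\exp(O(q^{-1/4})),
\]
where $a'=(a-\theta q^{1/20})_+$ and $b'=(b-\theta q^{1/20})_+$.
\end{lem}

\begin{proof}
We may assume that $a',b'>0$. Let $\gamma=\theta((q+\tau)^{1/20}-q^{1/20})$. This function vanishes at both endpoints, and satisfies
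\[
|\gamma'|\le C(q+\tau)^{-19/20},\qquad|\gamma''|\le C(q+\tau)^{-39/20}.
\]
By the Cameron--Martin formula and an integration by parts, the probability equals
\[
\E^T_{a',b'}\Big[\1_{\{Y\ge0\}}\exp\Big(a'\gamma'(0)-b'\gamma'(T)+\int\gamma''Y-\frac12\int(\gamma')^2\Big)\Big].
\]
The event $\{Y\ge0\}$ has probability $1-e^{-2a'b'/T}$. Given this event, $Y$ is a three-dimensional Bessel bridge. It is thus dominated by $\max(a',b')+|\mathbf b_s|$, where $\mathbf b$ is a Brownian bridge in $\R^3$ from $0$ to $0$. The exponent is then bounded in absolute value by $Cq^{-1/4}+\int|\gamma''||\mathbf b|$. The last integral has Gaussian tails on the scale $\int|\gamma''|\sqrt\tau\le Cq^{-9/20}$, and the lemma follows.
\end{proof}

We used two consequences of this lemma. First, for $A\ge1$, we shift the path by $A$ and take $q=(A+|a|+|b|)^2$. This gives
\begin{equation}\label{e:ballot}
\P^T_{a,b}\big[Y_s\ge-A-\min(s,T-s)^{1/20}\text{ for all }s\big]\le C(A+|a|+|b|)^2/T ,
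\end{equation}
a bound which is trivial when $q>T$. Second, take $q=r$. Let $r$ be large, let $T$ be large given $r$, and let $a,b\in[\frac12r^{1/4},2r^{3/5}]$. For every curve $\gamma$ with $|\gamma|\le C(r+\tau)^{1/20}$,
\begin{equation}\label{e:ballot2}
\P^T_{a,b}[Y\ge\gamma]=(1+O(r^{-1/5}))\,2ab/T .
\end{equation}

\begin{lem}[The derivative martingale]\label{l:chaos}
Let $\g=1$. The measures $(2t-X_t)e^{2X_t-2t}\,dy$ on $\square_1$, and their restrictions $Z_t$ to $\{t^{1/4}\le2t-X_t\le t^{3/5}\}$, converge weakly in probability to the same finite nonnegative measure $Z^0$. Moreover $\P[Z^0\ne0]>0$.
\end{lem}

\begin{proof}
Let $R_t=2t-X_t$. We apply \eqref{e:barrier} and Lemma~\ref{l:first} with $n=t$, $\ell=1$ and $A=\log^2t$. After scaling, this gives
\[
\P[\max_{\square_1}X_t\ge2t-2]\le Ct^{-3/2}\log^Ct.
\]
By L\'evy's inequality and the Borel--Cantelli lemma, $\inf_{t,y}R_t(y)>-\infty$ almost surely.

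For $A>0$, the measures
\[
Z_t^A(dy)=(A+R_t)e^{2t-2R_t}\1_{\{R_s>-A\text{ for all }s\le t\}}\,dy
\]
form a nonnegative martingale, so they converge almost surely. Under the weight $e^{2t-2R_t}$, the process $R(y)$ is a standard Brownian motion. Under the weight $A^{-1}dZ_t^A/dy$, the process $A+R(y)$ is a three-dimensional Bessel process started at $A$. For the latter, $R_t\in[t^{1/4},t^{3/5}]$ with probability tending to $1$.

On the event $\{\inf R>-A\}$, both measures in the statement therefore differ from $Z_t^A$ by a measure whose expected total variation tends to $0$. This proves convergence. Since $Z^A_t$ increases with $A$, we also have $Z^0\ge\lim_tZ_t^A$ for every $A$.

Let $\tilde Z_t$ be the mass that $Z_t^2$ gives to the points where $R_s\ge s^{1/20}-1$ for all $s\le t$. The Bessel process started at $2$ stays above $1+s^{1/20}$ forever with positive probability. Hence $c\le\E\tilde Z_t\le2$.

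If $|y-y'|\ge e^{-s}$, the increments at $y$ and $y'$ after time $s$ are independent. Given the field up to time $s\le t$, the expected density of $\tilde Z_t$ at $y'$ is at most
\[
(2+R_s)e^{2s-2R_s}\1_{\{R_s\ge s^{1/20}-1\}}\le C\exp(2s-s^{1/20}).
\]
We sum over annuli around $y$, taking $s=t$ when $|y-y'|\le e^{-t}$. This gives $\E\tilde Z_t^{\,2}\le C$. The Paley--Zygmund inequality completes the proof.
\end{proof}

\begin{lem}[Nondegeneracy]\label{l:nondeg}
Let $\A=a_zI$ on $z+[0,1)^2$, where the $a_z\in[1,\Lambda]$ are i.i.d.\ and not constant. Then $p\cdot\Q(p)p>0$ for every $p\ne0$.
\end{lem}

\begin{proof}
Let $g_r=r^{-1}g(\cdot/r)$, where $g\in C_c^\infty(\R^2)$ is nonzero, and let $S=\int g_r\,p\cdot\Xi$. Let $\A'$ be obtained by resampling $a_z$, and define $S'$ accordingly. Write $E=p+\nabla\phi$ and $E'=p+\nabla\phi'$.

By the Liouville theorem, $w=\phi-\phi'$ is the finite-energy solution of $-\nabla\cdot\A'\nabla w=\nabla\cdot(\A-\A')E$. By Meyers' estimate, $\|\nabla w\|_{L^q(\R^2)}=\cO(1)$ for some $q<2$. We apply \eqref{e:ident} with $e=p$, and then H\"older's inequality. Uniformly for $|z|\le Cr$, this gives $S-S'=g_r(z)T+\cO(r^{-1-c})$, where
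\[
T=\int E\cdot(\A-\A')E'=(a_z-a_z')\int_{Q_z}|E|^2+\int\nabla w\cdot\A'\nabla w .
\]

The variable $T$ changes sign when $\A$ and $\A'$ are exchanged. Hence
\[
\cov(S,a_z)=\tfrac12\E[(S-S')(a_z-a_z')]=\theta g_r(z)+O(r^{-1-c}),
\]
where $\theta\ge\E[(a_z-a_z')_+^2\int_{Q_z}|E|^2]$. The event that $E$ vanishes on $Q_z$ does not depend on $a_z$. Its probability is less than $1$, since $\E\int_{Q_z}E=p$. Thus $\theta>0$. By Bessel's inequality,
\[
\liminf_{r\to\infty}\var S\ge\liminf_{r\to\infty}\sum_z\frac{\cov(S,a_z)^2}{\var a_0}\ge\frac{\theta^2}{\var a_0}\int g^2>0 ,
\]
and the lemma follows from \eqref{e:Q}.
\end{proof}

\end{document}
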